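\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\diam}{diam}

\title{A cubical Rips construction with acyclic kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F67, 20J06}
\keywords{Rips Construction, Cube Complexes, Hyperbolic Groups, Kan--Thurston Theorem}

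\begin{document}

\begin{abstract}
For every finite connected complex $K$ and every $d\geq\max\{\dim K,3\}$, we build a compact non-positively curved cube complex $Z$ of dimension $d$, whose fundamental group is hyperbolic of cohomological dimension $d$, and an acyclic map $Z\to K$ whose kernel on fundamental groups has two generators. In particular, every group of type $F$ is the quotient of a cocompactly cubulated hyperbolic group by a $2$-generated acyclic subgroup, and the Kan--Thurston theorem for finite complexes holds with hyperbolic groups.
\end{abstract}

\maketitle

\section{Introduction}

Rips~\cite{Rips} showed that every finitely presented group $Q$ is a quotient $\Gamma/N$, where $\Gamma$ is a $2$-dimensional hyperbolic group and $N$ has two generators. Arenas~\cite{Arenas} gave a version in which $\Gamma$ is cocompactly cubulated and may have large dimension. Given a non-elementary hyperbolic group $G$ that is the fundamental group of a compact special cube complex, she arranges that $N$ is a quotient of $G$ and that $\cd(G)-1\leq\cd(\Gamma)\leq\max\{\cd(G),2\}$.

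In that theorem the high-dimensional topology of $\Gamma$ comes from $G$, and only a presentation of $Q$ is used. We show that one can instead prescribe the whole homology of $\Gamma$ with coefficients in $Q$-modules. At the same time one can prescribe the exact cohomological dimension of $\Gamma$, and realise it by a cube complex.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro}
Let $K$ be a finite connected CW complex with $\pi_1K=Q$, and let $d\geq\max\{\dim K,3\}$. There is a short exact sequence
\[1\to N\to\Gamma\to Q\to1\]
with the following properties.
\begin{enumerate}
\item $\Gamma$ is hyperbolic, and is the fundamental group of a compact non-positively curved cube complex $Z$ of dimension $d$.
\item $N$ is generated by two elements. It is a quotient of every non-abelian group $G$ that is the fundamental group of a compact special cube complex.
\item $\Gamma\to Q$ is induced by a map $Z\to K$ that is an isomorphism on homology with coefficients in any $Q$-module. In particular $H_*(N;\Z)\cong H_*(\widetilde K;\Z)$.
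\item $\cd(\Gamma)=d$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:AM}
As in~\cite{Arenas}, special cube complexes have $2$-sided hyperplanes, so $G$ embeds in a right-angled Artin group~\cite{HW}. Antol\'in and Minasyan~\cite{AM} proved that non-abelian subgroups of right-angled Artin groups surject onto $F_2$. Thus the second assertion of (2) follows from the first.

Taking $K$ to be a presentation complex, we obtain every dimension $d\geq3$ for every $Q$ and $G$. When $\cd(G)\geq3$, the choice $d=\cd(G)$ gives the theorem of~\cite{Arenas} with an equality in place of its two bounds. When $\cd(G)\leq2$, that theorem already follows from~\cite{AM} and Rips' original groups, which are cubulated by~\cite{Wise04}.
\end{remark}

The range of $d$ is optimal. By (3) we need $d\geq\dim K$ whenever the top homology of $K$ is non-zero, and Proposition~\ref{prop:sharp} shows that $3$ cannot be replaced by $2$.

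\begin{corollary}\label{cor:intro}\leavevmode
\begin{enumerate}
\item A group $Q$ has a finite classifying space if and only if $Q\cong\Gamma/N$, where $\Gamma$ is a torsion-free cocompactly cubulated hyperbolic group and $N$ is $2$-generated and acyclic. One can take $\cd(\Gamma)=\max\{\cd(Q),3\}$.
\item If $Q$ is of type $F_{n+1}$, then $Q\cong\Gamma/N$ for such a $\Gamma$ and a $2$-generated $N$ with $H_i(N;\Z)=0$ for $1\leq i\leq n$.
\item The integral cohomology ring of any finite connected complex is that of a torsion-free cocompactly cubulated hyperbolic group.
\end{enumerate}
\end{corollary}

Earlier refinements of Rips' theorem make $\Gamma$ negatively curved~\cite{Wise98} or virtually special~\cite{HW}, give $N$ Property~(T)~\cite{OW}, or make $N$ a quotient of any given non-elementary hyperbolic group~\cite{BO}. Fournier-Facio and Sun~\cite{FFS} have a general small cancellation theorem with homological control, which does not address cubulation. For the groups of~\cite{Arenas}, Arenas later showed that the cubical presentation gives a classifying space~\cite{Arenas2}. She notes there that the cube complexes obtained from small cancellation generically have dimension far above $\cd(\Gamma)$; see also~\cite{Munro}.

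Conclusion (3) belongs to a different line of work. Kan and Thurston~\cite{KT} proved that every connected complex receives an acyclic map from an aspherical one, and finite versions were given in~\cite{BDH,Maunder}. The closest result to ours is due to Leary~\cite{Leary}, who makes the aspherical space a non-positively curved cube complex. His construction uses direct products, and so does not give hyperbolic groups in high dimensions. Januszkiewicz and \'Swi\k{a}tkowski~\cite{JS} realised every finite homotopy type as the orbit space $\underline{E}\Gamma/\Gamma$ of a hyperbolic group with torsion, which prescribes the rational homology of $\Gamma$. To our knowledge Corollary~\ref{cor:intro}(3) is new, even without the cubulation.

Our substitute for direct products is a counting argument. Using finite groups constructed by Otto~\cite{Otto}, we pack a malnormal collection of copies of a given homology sphere into a complex with far fewer cells than copies. There are then enough spheres to cancel all the homology of that complex by acylindrical gluings.

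We do not claim that $N$ is finitely presented or that $Z$ is locally CAT$(-1)$, and we do not treat groups $G$ that are only virtually special.

\subsection{Structure of the paper}
Section~\ref{sec:back} collects the facts we need about cube complexes and finite groups. Section~\ref{sec:noise} constructs acyclic hyperbolic complexes; its main result is Theorem~\ref{thm:caps}. Section~\ref{sec:main} makes the kernel $2$-generated and proves Theorem~\ref{thm:main}. The part of the argument concerning cohomological dimension is in Section~\ref{sec:coho}.

\section{Background}\label{sec:back}

A map $Y\to K$ of connected complexes is \emph{acyclic} if it induces an isomorphism on homology for every local coefficient system on $K$. Such a map is $\pi_1$-surjective.

\subsection{Cube complexes}
A \emph{hyperbolic complex} will mean a compact non-positively curved cube complex, each of whose components has hyperbolic fundamental group. We call the vertices of a link \emph{germs}. A subcomplex is \emph{locally convex} if its links are full in the ambient links. Its \emph{elevations} are then the components of its preimage in the universal covers of the ambient components, and they are convex.

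An indexed collection of locally convex subcomplexes is \emph{malnormal} if no non-trivial deck transformation preserves two distinct elevations. Elevations with different indices count as distinct. Malnormality persists when a member is replaced by a malnormal collection inside it.

We use three standard facts about CAT(0) cube complexes.
\begin{enumerate}
\item[(F1)] A proper cocompact one is hyperbolic if and only if it contains no flat plane~\cite[III.H.1.5]{BH}.
\item[(F2)] One is hyperbolic if and only if $\min\{p,q\}$ is bounded over all combinatorially isometrically embedded rectangles $[0,p]\times[0,q]$~\cite[Theorem~1.1]{Genevois}. The convex hull of such a rectangle is the product of the hulls of two adjacent sides~\cite[Lemma~2.5]{CS}.
\item[(F3)] Let $U,U'$ be convex subcomplexes, and let $B$ be the nearest point projection of $U'$ to $U$. If $U\cap U'\neq\emptyset$ then $B=U\cap U'$. Otherwise there is an embedded subcomplex $B\times[0,1]$ meeting $U$ exactly in $B\times\{0\}=B$; see~\cite[Section~2]{BHS}.
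\end{enumerate}

\begin{lemma}\label{lem:glue}
Let $Y$ and $D_1,\dots,D_r$ be non-positively curved. Form $Y^+$ by gluing each $D_i$ to $Y$ along a subcomplex $\Sigma_i$ that is locally convex in both. Then $Y^+$ is non-positively curved. If $Y'\subset Y$ is locally convex and contains $\Sigma_i$ for all $i\in J$, then $Y'\cup\bigcup_{i\in J}D_i$ is locally convex in $Y^+$.
\end{lemma}

\begin{proof}
A simplex of a link whose germs all belong to $Y$ lies in the link in $Y$, and likewise for each $D_i$. A germ belonging to $D_i$ but not to $\Sigma_i$ has its whole star in the link in $D_i$. So every clique lies in the link in $Y$ or in a single $D_i$, and both assertions follow.
\end{proof}

This applies in particular to a cylinder $\Sigma\times[0,2]$ glued along its ends to two disjoint copies of $\Sigma$. We say that the cylinder \emph{joins} these copies.

\begin{theorem}[\cite{BF,Kapovich}]\label{thm:comb}
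Consider a finite graph of hyperbolic groups in which the edge groups are quasiconvex in the vertex groups. If there is a bound on the length of the paths in the Bass--Serre tree that are fixed by non-trivial elements, then the fundamental group is hyperbolic.
\end{theorem}

Our edge spaces will always be compact and locally convex, so quasiconvexity is automatic.

\begin{lemma}\label{lem:discs}
Let $Z$ be a compact non-positively curved cube complex obtained from a hyperbolic complex $V$ by attaching squared discs along their boundaries. If each disc has an interior vertex of degree at least $5$, then $Z$ is a hyperbolic complex.
\end{lemma}

\begin{proof}
A flat plane in $\widetilde Z$ meets a lifted open disc in a closed subset, which is also open by invariance of domain. It cannot contain the disc, because of the cone point. So it lies in a cover of $V$ and lifts to a flat plane in $\widetilde V$. Now use (F1).
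\end{proof}

\begin{lemma}\label{lem:loop}
Let $\ell$ be a locally convex embedded cycle whose two germs at some vertex have no common neighbour. If a non-trivial deck transformation preserves an elevation $\tilde\ell$ and a convex subcomplex $U$, then $\tilde\ell\subset U$. In particular $\ell$ is malnormal.
\end{lemma}

\begin{proof}
The transformation has an axis in $U$. If this axis were not $\tilde\ell$, the two lines would bound a flat strip~\cite[II.2.13]{BH}. The two germs would then be joined by a path of length $\pi$ in the link, so their closed stars would meet.
\end{proof}

\subsection{Finite groups without short coset cycles}
Let $\Phi$ be a group generated by a set $E$ of non-trivial involutions. For $\alpha\subset E$ put $\Phi_\alpha=\langle\alpha\rangle$. By a \emph{coset} we mean a left coset of some $\Phi_\alpha$; singletons and $\Phi$ are included. A \emph{coset cycle} of length $n\geq2$ is a family $(g_i,\alpha_i)_{i\in\Z/n}$ such that, for all $i$,
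\[g_{i+1}\in g_i\Phi_{\alpha_i}\qquad\text{and}\qquad g_i\Phi_{\alpha_{i-1}\cap\alpha_i}\cap g_{i+1}\Phi_{\alpha_i\cap\alpha_{i+1}}=\emptyset.\]

\begin{theorem}[Otto~\cite{Otto}; see also~\cite{Otto2}]\label{thm:otto}
For every finite set $E$ and every $n$, there is a finite such group $\Phi$ with no coset cycle of length at most $n$.
\end{theorem}

We need only $n=4$, through the following consequences.

\begin{lemma}\label{lem:cosets}
Suppose that $\Phi$ is finite and has no coset cycle of length at most $4$.
\begin{enumerate}
\item $\Phi_\alpha\cap\Phi_\beta=\Phi_{\alpha\cap\beta}$. So a non-empty intersection of cosets is a coset, and $E\cap\Phi_\alpha=\alpha$.
\item Pairwise intersecting cosets have a common element.
\item If $C,C'$ are disjoint cosets, there is a least coset $\mu(C,C')$ meeting both.
\end{enumerate}
\end{lemma}

\begin{proof}
If $h\in\Phi_\alpha\cap\Phi_\beta$, then $(1,\alpha),(h,\beta)$ is not a coset cycle, so $h\in\Phi_{\alpha\cap\beta}$. This gives (1).

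Suppose that three or four cosets $C_i$ are arranged cyclically and that consecutive ones meet. Choosing $g_i\in C_{i-1}\cap C_i$, we see that some three consecutive cosets have a common element. This proves (2) for three cosets, and the general case follows by induction using (1).

Finally, let $B$ and $B'$ be cosets that each meet both $C$ and $C'$. The cycle $C,B,C',B'$ shows that $B\cap B'\neq\emptyset$. By (2), the coset $B\cap B'$ meets both $C$ and $C'$. This proves (3).
\end{proof}

\section{Acyclic noise}\label{sec:noise}

The usual way to add noise to a space is to attach $2$-cells along long words, and this changes its homology. We use acyclic complexes instead. The goal of this section is to build them in every dimension, with a prescribed malnormal subcomplex.

\subsection{Tiles}
Let $I=[0,2]$, oriented and divided into two edges. Let $P$ be the pentagon made of five unit squares around a vertex. Identify each side of $P$ with $I$, so that three consecutive sides follow the boundary orientation and the other two oppose it. The \emph{models} are
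\[a_k=I^k\quad(k\geq0),\qquad b_k=P\times I^{k-2}\quad(k\geq2).\]
A \emph{face} of a model is a product of faces of its factors, the proper faces of $I$ and $P$ being endpoints, corners and sides. Each face is identified with a model by deleting its point factors and keeping the others in order.

\begin{definition}
A \emph{tiled complex} is a hyperbolic complex with a second, regular, CW structure. Its closed cells, the \emph{tiles}, are subcomplexes identified with models, compatibly with the identifications of faces.
\end{definition}

For a tiled complex $Y$, the skeleta $Y^{(k)}$ and chain groups $C_k(Y)$ refer to tiles, and gluings are understood to respect tiles. If $J$ is a path of tiles, then $Y\times J$ is tiled with $J$ as the last factor.

Tiles are locally convex. Indeed, at a cubical vertex interior to a tile $\tau$, the link is the join of the link in $\tau$ with a simplicial complex, and each tile containing $\tau$ corresponds to a simplex of the latter.

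Sending each tile to its model defines a chain map $\lambda$ from $C_*(Y)$ to the chain complex with basis $\{a_k,b_k\}$ and differential $\partial a_k=0$, $\partial b_{k+1}=a_k$. The last formula is the reason for including the pentagon. In particular,
\begin{equation}\label{eq:type}
\lambda(z)\in\Z a_k\quad\text{for every $k$-cycle }z.
\end{equation}

We begin with a $2$-dimensional example. Polygons with pairwise distinct corners are used in a similar way in~\cite{Wise98,Leary}. Let $\Lambda_n$ be the presentation complex of
\[\langle x_1,\dots,x_n\mid x_jx_{j+1}x_j^{-1}x_{j+2}^{-1}\quad(1\leq j\leq n-2)\rangle,\]
with each generator of length $6$ and each relator a $6\times6$ square. It collapses to $x_1\vee x_2$. In the link of the base vertex, the $j$-th relator joins the terminal germ of $x_j$ to both germs of $x_{j+1}$, and the initial germ of $x_j$ to both germs of $x_{j+2}$. This graph is simplicial. A triangle would have indices $j,j+1,j+2$, and its germ of $x_j$ would be both initial and terminal. So $\Lambda_n$ is a hyperbolic complex, and every loop $x_j$ is locally convex.

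Let $A$ be obtained from $\Lambda_{90}$ by attaching two pentagons, each made of five $3\times3$ squares, along
\[x_1x_{10}x_{20}x_{30}^{-1}x_{40}^{-1}\qquad\text{and}\qquad x_{50}x_{60}x_{70}x_{80}^{-1}x_{90}^{-1}.\]

\begin{lemma}\label{lem:A}
$A$ is an acyclic tiled complex, $\pi_1A$ is generated by $x=x_1$ and $y=x_2$, and the loop $x$ is locally convex and malnormal.
\end{lemma}

\begin{proof}
The ten new edges of the link are pairwise disjoint, and each joins germs that were at distance at least $3$. So $A$ is non-positively curved, and it is hyperbolic by Lemma~\ref{lem:discs}. In $H_1(\Lambda_{90})$ we have $x_j=x_2$ for $j\geq2$. The pentagons are therefore attached along the basis $x_1,x_2$, and $A$ is acyclic. The germs of $x_1$ are not adjacent and have no common neighbour, so Lemma~\ref{lem:loop} applies.

Divide each generator into three tiles. Orient the outer two away from the base vertex and the middle one along the generator. Each $6\times6$ square then splits into nine copies of $a_2$. Each pentagon splits into a central copy of $P$ and ten copies of $a_2$.
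\end{proof}

A \emph{copy of $A$} will always be a locally convex subcomplex. A connected complex is \emph{$A$-generated} if its fundamental group is normally generated by those of its copies of $A$.

\subsection{Packing}
The next space is an instance of the basic construction for a simple complex of finite groups. The idea of obtaining hyperbolicity in all dimensions from sufficiently complicated finite local groups is due to Januszkiewicz and \'Swi\k{a}tkowski~\cite{JS}.

\begin{proposition}\label{prop:pack}
Let $S$ be a non-empty tiled complex and $\varepsilon>0$. There are a tiled complex $X$ and a tile-preserving map $\rho:X\to S$ with $m$ sections, called \emph{sheets}, such that:
\begin{enumerate}
\item the sheets are locally convex and form a malnormal collection;
\item $X$ has at most $\varepsilon m$ tiles;
\item there is a \emph{balanced sequence} of distinct sheets $S_1,\dots,S_L$, with $L\geq2$ even: each tile of $X$ lies in as many $S_j$ with $j$ odd as with $j$ even.
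\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $S$ has $r$ tiles, and let $q$ be large. Let $E=\{\text{tiles of }S\}\times\{1,\dots,q\}$, take $\Phi$ from Theorem~\ref{thm:otto} with $n=4$, and put $m=|\Phi|$. For a point, cube or tile $\kappa$ of $S$, let $\alpha(\kappa)$ be the set of $(\sigma,i)\in E$ with $\kappa\subset\sigma$. Define
\[X=(\Phi\times S)/\!\sim,\qquad (g,p)\sim(h,p)\iff g^{-1}h\in\Phi_{\alpha(p)}.\]
Let $\rho$ be the projection to $S$, and let $S_g$ be the image of $\{g\}\times S$. For a cube or tile $\kappa$ of $X$, the set $\Phi(\kappa)=\{g:\kappa\subset S_g\}$ is a coset of $\Phi_{\alpha(\rho\kappa)}$. This coset and $\rho\kappa$ determine $\kappa$. We use the same notation for lifts to $\widetilde X$.

\smallskip
\textbf{Counting:} Put $n_\sigma=|\Phi_{\alpha(\sigma)}|\geq q$. There are $m/n_\sigma$ tiles over $\sigma$, so (2) holds if $q\geq r/\varepsilon$. Assign to each subset $U\subset\Phi$ the numbers $|U\cap\Phi(\kappa)|$, where $\kappa$ runs over the tiles of $X$. For large $q$ the number of possible outcomes is at most
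\[\prod_\sigma(n_\sigma+1)^{m/n_\sigma}\leq(q+1)^{rm/q}<2^m.\]
So two different subsets have the same outcome. After removing their intersection they are disjoint. They have the same size, since the cosets over one tile partition $\Phi$. Listing their elements alternately gives (3).

\smallskip
\textbf{Curvature:} If edges at a vertex of $S$ span a cube $\kappa$, then $\alpha(\kappa)$ is the intersection of their sets $\alpha$, because tiles are locally convex. Edges $c_1,\dots,c_j$ at a vertex of $X$ span a cube exactly when their images do and $\bigcap\Phi(c_i)\neq\emptyset$. By Lemma~\ref{lem:cosets}(1) this cube is unique, and its coset is $\bigcap\Phi(c_i)$. So links are simplicial, they are flag by Lemma~\ref{lem:cosets}(2), and sheets are locally convex.

Let $\delta$ be the largest combinatorial diameter of a tile of $S$.

\begin{claim}\label{clm:strip}
Let $B\subset\widetilde X$ be a convex subcomplex, with two cosets $C_v,C'_v$ assigned to each cubical vertex $v$. Suppose that for every edge $c=vw$ of $B$,
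\[C_v\cap\Phi(c)=C_w\cap\Phi(c)\neq\emptyset\quad\text{and}\quad C'_v\cap\Phi(c)=C'_w\cap\Phi(c)\neq\emptyset.\]
If $C_v\cap C'_v=\emptyset$ for some $v$, then $\diam B\leq\delta$.
\end{claim}

To see this, consider an edge $c=vw$. If $C_w$ meets $C'_w$, they have a common element in $\Phi(c)$ by Lemma~\ref{lem:cosets}(2), and this element lies in $C_v\cap C'_v$. So the two cosets are disjoint at every vertex. Put $\mu_v=\mu(C_v,C'_v)$. By minimality $\mu_v\subset\Phi(c)$. Hence $\mu_v$ meets $C_w$ and $C'_w$, and $\mu_w\subset\mu_v$. By symmetry all the $\mu_v$ equal one coset $g\Phi_\beta$, and $\beta\neq\emptyset$ because this coset meets two disjoint sets. Take $(\sigma,i)\in\beta$. For every edge $c$ of $B$ we have $g\in\Phi(c)$, and $(\sigma,i)\in\alpha(\rho c)$ by Lemma~\ref{lem:cosets}(1). So all edges of $B$ lie in one lift of the tile $\sigma$ of $S_g$. The claim follows.

\smallskip
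\textbf{Hyperbolicity:} Let $B_1\times B_2\subset\widetilde X$ be convex, with both factors of diameter greater than $\delta$. Let $c,c'$ be edges of $B_1$ at a vertex $p$. Apply the claim to $\{p\}\times B_2$, with $C_v=\Phi(c\times v)$ and $C'_v=\Phi(c'\times v)$. It shows that $c\times v$ and $c'\times v$ always map into a common sheet. The same holds with the factors exchanged, and it also holds for two edges spanning a square.

Thus any two edges at a vertex of $B_1\times B_2$ map into a common sheet. Their images in $S$ are therefore distinct, and span a square only if the edges themselves do. So $B_1\times B_2\to S$ is a local isometry, and $B_1\times B_2$ embeds isometrically in $\widetilde S$. Hyperbolicity of $\widetilde X$ now follows from (F2).

\smallskip
\textbf{Malnormality:} Suppose that $\gamma\neq1$ preserves distinct elevations $U,U'$ of $S_g,S_h$. The projection $B$ in (F3) is $\gamma$-invariant, hence unbounded. If $U\cap U'\neq\emptyset$, then $g\neq h$, and $C_v=\{g\}$, $C'_v=\{h\}$ contradict the claim. Otherwise $g\notin\Phi(v\times[0,1])$ for $v\in B$, and $C_v=\{g\}$, $C'_v=\Phi(v\times[0,1])$ contradict the claim.
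\end{proof}

\subsection{Caps}
For a tiled complex $Y$ and a union of tiles $B\subset Y$, we define a hyperbolic substitute $R(Y,B)$ for $Y\cup\cone(B)$. The definition is by induction on $\dim B$. It starts from $R(Y,\emptyset)=Y\sqcup\{o\}$, where $o$ is called the \emph{apex}.

\begin{definition}
Let $s$ be a model of dimension $k$, and put $\Sigma_s=R(s,\partial s)$. A \emph{cap} for $s$ is an acyclic, $A$-generated tiled complex $D_s$ of dimension $k+1$ that contains $\Sigma_s$ as a locally convex tiled subcomplex. If $k\geq1$, we also require $\Sigma_s$ to be malnormal in $D_s$.

Once caps have been chosen up to dimension $k=\dim B$, we obtain $R(Y,B)$ from $R(Y,B^{(k-1)})$ as follows. For each $k$-tile $\sigma$ of $B$, with model $s$, glue a copy $D_\sigma$ of $D_s$ along $\Sigma_\sigma=R(\sigma,\partial\sigma)$.
\end{definition}

The cap for $a_0$ is a copy of $I$ directed away from the apex, called a \emph{spoke}. Then $\Sigma_{a_1}$ is a triangle made of one tile and two spokes. It is tiled exactly like the loop $x\subset A$, with the apex as base vertex. We take $D_{a_1}=A$, and write $A_e$ for the cap over a $1$-tile $e$.

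By induction, Lemma~\ref{lem:glue} shows that $R(Y,B)$ is non-positively curved, and that $R(Y',B')$ is locally convex in it whenever $Y'\subset Y$ is a locally convex union of tiles and $B'\subset B\cap Y'$. In particular each $\Sigma_\sigma$ is locally convex, as the next step of the definition requires. Attaching spokes forms a free product. Each later step is an amalgam with the caps along subgroups that are malnormal in them. So Theorem~\ref{thm:comb} shows that $R(Y,B)$ is a tiled complex.

\begin{lemma}\label{lem:R}
Suppose that caps exist up to dimension $\dim B$, and that $B$ meets every component of $Y$.
\begin{enumerate}
\item There is a map $R(Y,B)\to Y\cup\cone(B)$, equal to the identity on $Y$ and natural under inclusions, that induces $\widetilde H_*(R(Y,B))\cong H_*(Y,B)$. On fundamental groups it is onto, with kernel normally generated by copies of $A$.
\item If $\sigma_1,\dots,\sigma_r$ are pairwise disjoint tiles meeting $B$, where $r\geq0$, then $Y$ and the $R(\sigma_i,\sigma_i\cap B)$ form a malnormal collection in $R(Y,B)$.
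\item If $\dim B=1$, then $Y$ and the caps $A_e$ form a malnormal collection in $R(Y,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Inductively, $\Sigma_s$ maps to $s\cup\cone(\partial s)$ by a $\pi_1$-surjective homology isomorphism. Extend this to a map $D_s\to\cone(s)$, and use the extension over every tile with model $s$. Caps are acyclic and $A$-generated, so the assertions follow from the Mayer--Vietoris and van Kampen theorems.

(2) Put $R_j=R(Y,B^{(j)})$ and induct on $j$. For $j=0$, slide the spokes ending in each $\sigma_i$ along one of them. This shows that the groups in question are distinct factors of a single free product decomposition of $\pi_1R_0$.

For $j\geq1$, view $R_j$ as a star of spaces with centre $R_{j-1}$ and the new caps as leaves. Since $\Sigma_\sigma$ is malnormal in $D_\sigma$, an element $\gamma\neq1$ fixes at most one central vertex of the Bass--Serre tree. An elevation $U$ of a member of our collection determines a subtree $T_U$. Its vertices are the central spaces that $U$ meets and the lifted caps that $U$ contains. This subtree contains every neighbour of each of its cap vertices. If $U\neq U'$, then $T_U$ and $T_{U'}$ share no cap vertex, because the $\sigma_i$ are disjoint.

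Suppose that $\gamma$ preserves $U$ and $U'$. If the subtrees were disjoint, $\gamma$ would fix the shortest path between them, whose ends are distinct central vertices. So they meet in one central vertex, which $\gamma$ fixes. By convexity, $U$ and $U'$ meet that vertex space in two distinct elevations of the collection at level $j-1$. This contradicts the induction hypothesis.

(3) The link of the apex in $R_0$ is discrete. By Lemma~\ref{lem:loop} and (2), $Y$ and the triangles $\Sigma_e$ form a malnormal collection in $R_0$. Suppose that $\gamma\neq1$ preserves two distinct elevations of members of $\{Y,A_e\}$ in $\widetilde R_1$. The path between the corresponding vertices of the tree contains exactly one central vertex. There $\gamma$ preserves two distinct elevations of members of $\{Y,\Sigma_e\}$, a contradiction.
\end{proof}

By (1), $\Sigma_s$ has the homology of a $k$-sphere, with a \emph{fundamental class} corresponding to $s\in H_k(s,\partial s)$.

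\begin{theorem}\label{thm:caps}
Every model has a cap. Consequently every non-empty tiled complex $Y$ is a malnormal subcomplex of an acyclic, $A$-generated tiled complex $R(Y,Y)$ of dimension $\dim Y+1$.
\end{theorem}

\begin{proof}
The second statement follows from the first and Lemma~\ref{lem:R}. Let $k\geq2$, assume that caps exist in dimensions below $k$, and write $a=a_k$ and $b=b_k$. We construct one complex that is a cap for both.

\smallskip
\textbf{A supply of spheres:} Apply Proposition~\ref{prop:pack} to $\Sigma_a\sqcup\Sigma_b$. This gives a complex $X_0$ with a balanced sequence of some length $L$. Now apply it to $X_0$. This gives a $k$-dimensional complex $X$ with $m$ copies of $X_0$ as sheets. Let $n$ be the number of $k$-tiles of $X$. Since $1\leq n\leq\varepsilon m$, we may arrange that
\begin{equation}\label{eq:count}
m\geq(2k+1)(n+2k+2)+2.
\end{equation}
A \emph{sphere} will mean a copy of $\Sigma_a$ or $\Sigma_b$ that is a component of a sheet of one of these copies of $X_0$. The spheres form a malnormal collection in $X$. Each copy of $X_0$ supplies, for either model, $L$ spheres whose fundamental cycles $z_1,\dots,z_L$ satisfy
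\begin{equation}\label{eq:balance}
\textstyle\sum_j(-1)^jz_j=0\quad\text{in }C_k(X).
\end{equation}

Let $u$ be a copy of $b_{k+1}$. Among its $2k+3$ facets choose $\sigma_a$ and $\sigma_b$, with models $a$ and $b$. Put
\[X'=X\sqcup u,\qquad M=R\bigl(X',X'^{(k-1)}\bigr).\]
By Lemma~\ref{lem:R}(1), the reduced homology of $M$ is concentrated in degree $k$, where it is $C_k(X')/\langle\partial u\rangle$. The fundamental class of $\Sigma_\sigma$ is represented by $\sigma$, and that of a sphere by its fundamental cycle.

\smallskip
\textbf{The graph of spaces:} Consider the following $n+2k+2$ pairs of subcomplexes of $M$:
\begin{itemize}
\item $(\Sigma_\sigma,\Sigma_{\sigma_s})$, for each $k$-tile $\sigma\neq\sigma_a,\sigma_b$ of $X'$, where $s$ is the model of $\sigma$;
\item $(\Sigma_{\sigma_b},\Sigma')$, where $\Sigma'$ is one sphere of model $b$.
\end{itemize}
Let $J$ be a path of tiles $J_1,\dots,J_L$ with alternating orientations. For each pair, of model $s$ say, take a \emph{tube}
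\[R\bigl(s\times J,(s\times J)^{(k-1)}\bigr).\]
Its two \emph{ends} are the complexes $\Sigma_\sigma$ for the tiles $\sigma$ of $s\times\partial J$. Its \emph{sides} are the complexes $\Sigma_{\tau\times J_j}$, where $\tau$ is a facet of $s$.

Join the two ends by cylinders to the two members of the pair. For each facet $\tau$, take an unused copy of $X_0$, and join the sides $\Sigma_{\tau\times J_1},\dots,\Sigma_{\tau\times J_L}$ to its $L$ spheres of the appropriate model, in order. A $k$-dimensional model has at most $2k+1$ facets. So by \eqref{eq:count} we can do this, reserve a separate copy of $X_0$ for $\Sigma'$, and still leave one copy unused. Call the result $W$. It is non-positively curved of dimension $k+1$, and is a graph of spaces whose vertex spaces are $M$ and the tubes.

\smallskip
\textbf{Hyperbolicity:} Call an edge of the Bass--Serre tree \emph{terminal} if it is attached to $M$ along a sphere. Every edge attached to a side is terminal. For $\gamma\neq1$, Lemma~\ref{lem:R}(2) gives two facts.
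\begin{enumerate}
\item[(i)] If $\gamma$ preserves an elevation of a sphere in $\widetilde M$, it preserves no other elevation of a sphere there, and no elevation of any $\Sigma_\sigma$. In particular, if $\gamma$ fixes a terminal edge, it fixes no other edge at its $M$-vertex.
\item[(ii)] The two ends of a tube form a malnormal collection in it. So if $\gamma$ fixes two edges at a tube vertex, one of them is terminal.
\end{enumerate}
Thus every tube vertex interior to a fixed path is adjacent to an endpoint of the path. The two kinds of vertex alternate, so the path has length at most $4$. By Theorem~\ref{thm:comb}, $W$ is a tiled complex. By (i), a non-trivial element preserving an elevation of an unused sphere fixes no edge at all. So the unused spheres are malnormal in $W$.

\smallskip
\textbf{Homology:} All vertex and edge spaces of $W$ have reduced homology concentrated in degree $k\geq2$. We claim that the Mayer--Vietoris map
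\begin{equation}\label{eq:MV}
\bigoplus_{\text{cylinders}}\Z\longrightarrow H_k(M)\oplus\bigoplus_{\text{tubes}}H_k(\text{tube})
\end{equation}
is an isomorphism.

The group $H_k$ of a tube is $C_k(s\times J)/\partial C_{k+1}(s\times J)$. It is free on the sides and one end. We cancel these generators against their cylinders, which identifies each with a class in $M$. The chain $c=\sum_j(-1)^jJ_j$ runs from one endpoint of $J$ to the other. Computing $\partial(s\times c)$ shows that the two ends differ in the tube by $\pm\,\partial s\times c$. By \eqref{eq:balance}, each $\tau\times c$ has been identified with zero. So the remaining cylinder of the tube maps, up to sign, to the difference of the two members of its pair in $H_k(M)$.

It remains to check that $\partial u$, the elements $\sigma-\sigma_s$, and $\sigma_b-z'$ form a basis of $C_k(X')$, where $z'$ is the fundamental cycle of $\Sigma'$. The $\sigma-\sigma_s$ form a basis of the kernel of $\lambda:C_k(X')\to\Z a\oplus\Z b$. Moreover $\lambda(\partial u)=a$, and $\lambda(\sigma_b-z')\in b+\Z a$ by \eqref{eq:type}. This proves the claim.

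\smallskip
\textbf{The cap:} Let $\Theta\subset W$ be the following graph. In each vertex space take the spokes at its apex, and in each cylinder take the segment through the apex of the edge space. Then $\Theta$ is homotopy equivalent to the underlying graph of $W$. Since \eqref{eq:MV} is an isomorphism, $H_*(W,\Theta)=0$. Hence
\[D=R(W,\Theta)\]
is an acyclic tiled complex of dimension $k+1$. The group $\pi_1(W\cup\cone\Theta)$ is normally generated by the vertex spaces. These are $A$-generated by Lemma~\ref{lem:R}(1), because $k\geq2$. So $D$ is $A$-generated. Finally, $W$ is malnormal in $D$ by Lemma~\ref{lem:R}(2). An unused sphere of either model therefore makes $D$ a cap for that model.
\end{proof}

We can now run Maunder's proof of the Kan--Thurston theorem~\cite{Maunder}, as Leary does in~\cite{Leary}.

\begin{corollary}\label{cor:KT}
For every finite connected simplicial complex $K$ there are a tiled complex $T(K)$ of the same dimension and an acyclic map $T(K)\to K$. Its kernel on fundamental groups is normally generated by copies of $A$, each of which maps into a simplex.
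\end{corollary}

\begin{proof}
Let $T(K^{(1)})=K^{(1)}$, with each edge a tile. For each simplex $\sigma$ of dimension at least $2$, in order of dimension, attach $T(\sigma)=R(T(\partial\sigma),T(\partial\sigma))$ along $T(\partial\sigma)$, and extend the map so that $T(\sigma)$ goes into $\sigma$. By Lemma~\ref{lem:glue}, subcomplexes of $K$ give locally convex subcomplexes at every stage. Theorem~\ref{thm:comb} gives hyperbolicity, since $T(\partial\sigma)$ is malnormal in $T(\sigma)$. Each $T(\sigma)$ is acyclic and $A$-generated, and local systems on $K$ are constant on simplices. The remaining assertions follow by induction from the Mayer--Vietoris and van Kampen theorems.
\end{proof}

To control the number of generators we need one more feature of the case $k=2$. The resulting cap is generated by a malnormal collection of copies of $A$, with one copy to spare.

\begin{lemma}\label{lem:Xi}
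There are an acyclic $3$-dimensional tiled complex $\Xi$, a maximal tree in $\Xi^{(1)}$, and a malnormal collection $A',A^1,\dots,A^p$ of copies of $A$ in $\Xi$, with the following property. The groups $\pi_1A^1,\dots,\pi_1A^p$, moved along the tree from their base vertices to a common basepoint, generate $\pi_1\Xi$.
\end{lemma}

\begin{proof}
Let $\Xi=R(W,\Theta)$ be the complex constructed for $k=2$. Let the $A^i$ be the caps $A_e\subset M$ over the $1$-tiles of $X'$, together with the caps over the $1$-tiles of $\Theta$. Let $A'$ be one of the caps in an unused sphere $R(a_2,\partial a_2)$. Choose a maximal tree containing the spoke from the apex of $\Xi$ to the apex of $M$.

By Lemma~\ref{lem:R}(3), applied to $\Xi$ and to the sphere, malnormality reduces to showing that the $A_e\subset M$ and the unused sphere form a malnormal collection in $W$. The same lemma shows that the $A_e$ and all the spheres form one in $M$. So if $\gamma\neq1$ preserves an elevation of a member of our collection at some $M$-vertex, it preserves no other one there and fixes no terminal edge there. Suppose this happens at two different $M$-vertices. The path between them starts and ends with non-terminal edges. But its second edge is terminal by (ii), and is then its last edge by (i). This is a contradiction.

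Close up each path in $W$ between tile vertices of $\Theta$ by two spokes of $\Xi$. The resulting loops and the caps over $\Theta$ generate $\pi_1\Xi$. Let $H$ be the subgroup generated by the $\pi_1A^i$. Paths in $\Theta$ give elements of $H$. For any $Y$, the group $\pi_1R(Y,Y^{(1)})$ is generated by its caps $A_e$, based at the apex. So paths in $M$ give elements of $H$. Each cap $A_e$ of a tube lies in a side, and is carried into $M$ along a segment of $\Theta$. So paths in tubes also give elements of $H$. Therefore $H=\pi_1\Xi$.
\end{proof}

\section{Main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $K$ be a finite connected CW complex with $\pi_1K=Q$, and let $d\geq\max\{\dim K,3\}$. There is a short exact sequence $1\to N\to\Gamma\to Q\to1$ such that:
\begin{enumerate}
\item $\Gamma=\pi_1Z$ for a connected hyperbolic complex $Z$ of dimension $d$;
\item $N$ is generated by two elements, and so is a quotient of every non-abelian fundamental group of a compact special cube complex;
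\item $\Gamma\to Q$ is induced by an acyclic map $Z\to K$, and $H_*(N;\Z)\cong H_*(\widetilde K;\Z)$;
\item $\cd(\Gamma)=d$.
\end{enumerate}
\end{theorem}

The proof uses an acyclic, $A$-generated tiled complex $B_d$ with $\dim B_d=\cd(\pi_1B_d)=d$. Its only role is to fix the dimension, and we construct it in Proposition~\ref{prop:Bd}.

\begin{proof}
Replace $K$ by a homotopy equivalent finite simplicial complex of the same dimension. Let $T=T(K)\vee B_d$, and extend the map of Corollary~\ref{cor:KT} by collapsing $B_d$. We get an acyclic map $f:T\to K$. Its kernel is normally generated by copies $A_1,\dots,A_r$ of $A$, on each of which $f$ is null-homotopic.

\smallskip
\textbf{The two generators:} Let $A_0$ be a further copy of $A$, with base vertex $*$ and generators $x,y$. Take a copy of $\Lambda_n$, with $n$ as large as needed below, and call its generators $t_1,\dots,t_n$. Glue it to $A_0$ along $t_1=x$, and put $t=t_2$. The result is a hyperbolic complex with group $\pi_1A_0*\langle t\rangle$.

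Call $t_{10},t_{20},\dots$ the \emph{reserved} generators. We shall use words
\begin{equation}\label{eq:w}
w=u_1u_2^{\ell}u_3u_4^{-\ell}u_5^{-1},
\end{equation}
where the $u_i$ are distinct reserved generators. Such a word represents an element of the free group $\langle x,t\rangle$, and it becomes $t$ when $x$ is killed. Let $w_y$ be the word with $\ell=3$ and $u_i=t_{10i}$. There is a number $h$, independent of $n$, such that
\begin{equation}\label{eq:h}
t^{-1}w_y\in\langle t^jxt^{-j}:|j|\leq h\rangle.
\end{equation}

\smallskip
\textbf{A graph of spaces:} Take $A_0\cup\Lambda_n$, the complex $T$, and as many copies of $\Xi$ as are needed below. Connect $*$ by an arc of length $2$ to every tile vertex of $T$ and of each copy of $\Xi$. We use these arcs to regard paths between such vertices as loops at $*$. In particular, each $1$-tile $e$ gives a triangular loop $s_e$. Now attach cylinders $A\times I$ of three kinds.
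\begin{enumerate}
\item[(a)] In every copy of $\Xi$, join each of $A^1,\dots,A^p$ to $A_0$.
\item[(b)] For each loop $g=s_e^{\pm1}t^j$, with $e$ a $1$-tile of $T$ and $|j|\leq h$, join $A'$ in a new copy of $\Xi$ to $A_0$.
\item[(c)] For each $1\leq i\leq r$, join $A'$ in a new copy of $\Xi$ to $A_i\subset T$.
\end{enumerate}
Call the result $V$. It is non-positively curved of dimension $d$. Every cylinder has exactly one end in a copy of $\Xi$, and the ends in each copy form a malnormal collection. So paths fixed by non-trivial elements in the Bass--Serre tree have length at most $2$, and $V$ is a hyperbolic complex.

For a cylinder $c$, let $\tau_c$ be the loop at $*$ that follows an arc into $\Xi$, crosses $c$ along the base vertex of $A$, and in case (c) returns to $*$ by an arc. Put $g_c=g$ in case (b), and $g_c=1$ otherwise. Fix a maximal tree in $T^{(1)}$, and use the tree of Lemma~\ref{lem:Xi} in each copy of $\Xi$. Let $\mathcal S$ consist of the loops
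\[y,\qquad s_e\ \text{ for $e$ in one of these trees},\qquad \tau_cg_c^{-1}\ \text{ for each cylinder $c$}.\]
All of them have even length. They are also \emph{straight}: at each interior vertex of the path, the two germs are distinct and non-adjacent. Indeed, tiles and generators are straight, the arcs lie in no square, the two germs of $t$ are non-adjacent, and the germ of a cylinder at $*$ is adjacent only to germs of $A_0$.

\smallskip
\textbf{The complex $Z$:} For $s\in\mathcal S$ of length $2\ell$, choose a word $w_s$ as in \eqref{eq:w}. Keep the earlier choice of $w_y$, and use disjoint sets of reserved generators for different loops. Attach a hexagon along $sw_s$, with sides $s,u_1,u_2^\ell,u_3,u_4^{-\ell},u_5^{-1}$. The side lengths are $2\ell,6,6\ell,6,6\ell,6$. They are realised by six rectangles around a central vertex, meeting along segments of lengths $3,\ell,3,5\ell,3,\ell$. Let $Z$ be the result, and put $\Gamma=\pi_1Z$.

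We check the link condition. Each corner of a hexagon adds an edge to the link of $*$. This edge joins a reserved germ $\xi$ to a germ $\xi'$, which either belongs to a different reserved generator or is an end of $s$. Every reserved germ lies in at most one such edge. Each other boundary vertex of a hexagon adds a new germ with two neighbours. These neighbours are distinct and are non-adjacent even after the corner edges are added, so the new germ lies in no triangle.

Let $\xi$ belong to $t_i$. In $V$, every germ within distance $2$ of $\xi$ belongs to some $t_j$ with $|i-j|\leq4$, so $\xi'$ is not among them. Also, the neighbours of $\xi$ in $V$ lie in no corner edge. Thus the corner edges create neither double edges nor triangles. Hence $Z$ is non-positively curved, and it is hyperbolic by Lemma~\ref{lem:discs}. This proves (1).

Since $*\notin T$, no new edge joins two germs of $T$. So $T$ remains locally convex, and $\pi_1B_d$ embeds in $\Gamma$. This proves (4).

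\smallskip
\textbf{The acyclic map:} Form a space $K'$ by the same pattern as $V$, replacing $T$ by $K$, each of $A_0$ and the copies of $\Xi$ by a point, each cylinder by an arc, and $\Lambda_n$ by the circle $t$. The map $f$ and null-homotopies of the $f|_{A_i}$ give a map $V\to K'$. Since $A$ and $\Xi$ are acyclic, this map is acyclic by Mayer--Vietoris. By van Kampen's theorem its kernel is normally generated by $A_0$, the copies of $\Xi$, and $A_1,\dots,A_r$.

Attach $2$-cells to $K'$ along the images of the $sw_s$, and call the result $K''$. By excision the induced map $Z\to K''$ is acyclic, and its kernel has the same normal generators.

Now $K'$ is homotopy equivalent to the wedge of $K$ with circles representing $t$, the $s_e$ in $\mathcal S$, and the $\tau_c$. In $K'$ the loop $y$ is trivial and each $w_s$ is homotopic to $t$. So the cell $yw_y$ cancels the circle $t$. The cells belonging to the $s_e$ then cancel those circles. After that each $g_c$ lies in $\pi_1K$, and the remaining cells cancel the $\tau_c$. Thus $K''\simeq K$, and we have an acyclic map $Z\to K$. Taking coefficients in $\Z Q$ identifies the homology of its kernel with that of $\widetilde K$. This proves (3).

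\smallskip
\textbf{The kernel:} Let $N=\langle x,t\rangle\leq\Gamma$. It lies in the kernel of $\Gamma\to Q$. It contains every $w_s$, and hence every $s\in\mathcal S$. In particular it contains $y$, so it contains $H=\pi_1A_0$. Since $w_y=y^{-1}$ in $\Gamma$, \eqref{eq:h} gives
\begin{equation}\label{eq:N}
N=\langle t^jHt^{-j}:|j|\leq h\rangle.
\end{equation}

The cylinders (a) show that each $\pi_1A^i=\tau_cH\tau_c^{-1}$ lies in $N$. By Lemma~\ref{lem:Xi}, and because $N$ contains the triangles over the maximal trees, every path between tile vertices in a copy of $\Xi$ gives an element of $N$. In particular each $\pi_1A'$ lies in $N$.

For a cylinder of kind (b) we therefore have $\tau_cH\tau_c^{-1}\leq N$ and $\tau_c\in Ng_c$. Hence $g_cHg_c^{-1}\leq N$. By \eqref{eq:N} it follows that $s_e^{\pm1}Ns_e^{\mp1}\leq N$ for every $1$-tile $e$ of $T$. These $s_e$ generate $\Gamma$ together with $N$, so $N$ is normal.

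Finally, the cylinders (c) show that $N$ contains $\pi_1A_1,\dots,\pi_1A_r$. So $N$ contains all the normal generators of the kernel found above, and is equal to it. With Remark~\ref{rem:AM}, this proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
A group $Q$ with a finite classifying space has one of dimension at most $\max\{\cd(Q),3\}$~\cite[VIII.7.1]{Brown}, and we apply Theorem~\ref{thm:main} to it. Conversely, if $Q=\Gamma/N$ is as in (1), then $Q$ is finitely presented. The cover corresponding to $N$ of a finite classifying space for $\Gamma$ gives a finite free resolution of $\Z$ over $\Z Q$. So $Q$ has a finite classifying space, by the same reference. For (2), take $K$ with $n$-connected universal cover. For (3), note that an acyclic map induces an isomorphism of cohomology rings.
\end{proof}

\section{Cohomological dimension}\label{sec:coho}

Suppose that $\Pi$ has a finite classifying space $B$ of dimension $d$. Then $\cd(\Pi)=d$ if and only if $H^d(\Pi;\Z\Pi)\neq0$~\cite[VIII.6.7]{Brown}. Dualising the top boundary map of $\widetilde B$ gives $H_d(\Pi;\mathcal M)\cong\operatorname{Hom}_\Pi(H^d(\Pi;\Z\Pi),\mathcal M)$ for every module $\mathcal M$. So $\cd(\Pi)=d$ exactly when $B$ carries a non-zero $d$-cycle with some local coefficients.

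\begin{proposition}\label{prop:Bd}
For every $d\geq2$ there is an acyclic, $A$-generated tiled complex $B_d$ with $\dim B_d=\cd(\pi_1B_d)=d$.
\end{proposition}

\begin{proof}
Take $B_2=A$. Its fundamental group is non-trivial and perfect, so it is not free, and it has cohomological dimension $2$ by Stallings' theorem.

Given $B_d$, let $z$ be a non-zero $d$-cycle with coefficients in a local system $\mathcal M$. Apply Proposition~\ref{prop:pack} to obtain $\rho:X\to B_d$ with a balanced sequence $S_1,\dots,S_L$. Form $W$ from two copies of $R(X,X)$ by joining the two copies of each $S_j$ with a cylinder. The $S_j$ form a malnormal collection in $R(X,X)$, so $W$ is a tiled complex of dimension $d+1$.

Let $Y\subset W$ be the union of the two copies of $X$ and the cylinders. It is locally convex by Lemma~\ref{lem:glue}, and $\rho$ extends over it. Let $z_j$ be the copy of $z$ in $S_j$. Since the sequence is balanced, $\sum_j(-1)^jz_j=0$ in $C_d(X;\rho^*\mathcal M)$. Therefore $\sum_j(-1)^jz_j\times I$ is a non-zero $(d+1)$-cycle in $Y$. It follows that $\cd(\pi_1W)=d+1$.

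The vertex and edge spaces of $W$ are acyclic. Let $\Theta$ consist of the spokes at the two apexes and one segment through a tile vertex in each cylinder. Then $H_*(W,\Theta)=0$. As in the last step of Theorem~\ref{thm:caps}, $B_{d+1}=R(W,\Theta)$ is acyclic and $A$-generated. It has dimension $d+1$, and its fundamental group contains $\pi_1W$.
\end{proof}

This supplies the last ingredient of Theorem~\ref{thm:main}. We end by showing that its bound $d\geq3$ is needed.

\begin{proposition}\label{prop:sharp}
Let $Q=\Z^2*\Z$, which has a finite $2$-dimensional classifying space. If $Q\cong\Gamma/N$ with $\Gamma$ torsion-free hyperbolic and $N$ finitely generated and acyclic, then $\cd(\Gamma)\geq3$.
\end{proposition}

\begin{proof}
Since $N$ is acyclic, $\chi(\Gamma)=\chi(Q)=-1$. Since $Q$ is not hyperbolic, $N$ is non-trivial and hence infinite. A group with an infinite, finitely generated normal subgroup of infinite index has vanishing first $\ell^2$-Betti number~\cite[Th\'eor\`eme~6.8]{Gaboriau}. If $\cd(\Gamma)\leq2$, this would give $\chi(\Gamma)=b_2^{(2)}(\Gamma)\geq0$.
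\end{proof}

\end{document}
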